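# Nonlinear Landau damping and scattering for the Coulomb electron gas in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the homogeneous electron gas at positive temperature is asymptotically stable for the nonlinear Hartree equation on $\mathbb R^3$ with the unscreened Coulomb interaction. This holds for every density, temperature and repulsive coupling constant. The perturbation is small, but need not be symmetric or neutral. The electric field tends to zero in $L^2$, and the density matrix scatters to a free solution with no logarithmic phase correction.

## 1. Introduction

Let $p=-i\nabla$ on $L^2(\mathbb R^3)$, and let $\rho(K)(x)=K(x,x)$ be the density of an operator $K$. The Hartree (reduced Hartree–Fock) equation for electrons in a uniform positive background is
$$
i\partial_t\gamma=[p^2+V,\gamma],\qquad \gamma=g(p)+Q,\qquad -\Delta V=\rho(Q).\tag{1.1}
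$$
We write $g$ also for the operator $g(p)$. It is a stationary state of constant density $n=\rho(g)$. We assume:

**(H)** $g=f^2$ with $f$ radial, positive and Schwartz, and $g(\xi)\asymp e^{-\beta|\xi|^2}$ for some $\beta>0$.

This includes every Fermi–Dirac state $(e^{\beta(|\xi|^2-\mu_0)}+1)^{-1}$, every Maxwellian, and the Bose–Einstein states with $\mu_0<0$. A positive coupling constant can be absorbed into $\gamma$.

### Known results

The stability theory of such states began with Lewin and Sabin [1]. It was developed by Chen–Hong–Pavlović [2], Collot–de Suzzoni [3], Hadama [4] and Borie–Hadama–Sabin [5]. Collot, Danesi, de Suzzoni and Malézé [6] included a small exchange term in dimensions $d\ge4$, and Nguyen and You [7] reached $d=3$. All these results require a short-range interaction, with bounded Fourier transform.

For the Coulomb interaction, the uniform Penrose condition behind these results fails for every nontrivial equilibrium. Nguyen and You [8] showed that the linearized equation carries oscillating waves, the *plasmons*. The linear theory was extended in [9, 10]. The nonlinear problem is called "a major open problem in both the Vlasov and Hartree cases" in [5]. To our knowledge it has remained open for (1.1) for every $g\neq0$.

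For the classical Vlasov–Poisson system in the whole space, nonlinear damping is known near the Poisson equilibrium [11, 12]. There, plasma waves of wave number $k$ are damped at rate $|k|$. Under (H) the rate is only $|k|^{-3}e^{-c/|k|^2}$.

### The result

Let $\mathcal H^m$ be the space of kernels with finite norm
$$
\|K\|_{\mathcal H^m}=\big\|R\mapsto K(R\,\cdot,R\,\cdot)\big\|_{H^2(SO(3);H^m(\mathbb R^6))}.
$$
Thus $K$, and its commutators with up to two components of $x\times p$, have kernels in $H^m$.

**Theorem.** *Assume (H). There is $\varepsilon_0>0$ with the following property. Let $Q_0=K_1K_2^*$ be self-adjoint, with $\|K_j\|_{\mathcal H^4}\le\varepsilon\le\varepsilon_0$. Then (1.1) has a unique global solution with $Q(0)=Q_0$, $Q\in C(\mathbb R;\mathcal H^4)$ and $V\in C(\mathbb R;\dot H^1)$. It satisfies:*

1. *(Stability.)* $\sup_t\|Q(t)\|_{\rm HS}+\|\nabla V\|_{L^\infty_tL^2_x\cap L^4_tL^3_x}\lesssim\varepsilon^2$.
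2. *(Landau damping.)* $\|\nabla V(t)\|_{L^2}\to0$ *as* $t\to\pm\infty$.
3. *(Scattering.)* $e^{itp^2}Q(t)e^{-itp^2}$ *converges in Hilbert–Schmidt norm as* $t\to\pm\infty$.

The theorem covers all small, smooth, localized perturbations. Indeed, with $\Lambda=p^2+|x|^2$, the factorization $Q_0=\Lambda^{-4}(Q_0\Lambda^4)^*$ shows that $\|\Lambda^8Q_0\Lambda^8\|_{\rm HS}\le c\varepsilon^2$ is sufficient. We do not assume $\operatorname{Tr}Q_0=0$, so $V$ may have a $1/|x|$ tail.

We do not treat the exchange term or zero temperature, and our constants are not uniform in the semiclassical limit.

### Method

We split $V=\Phi+\partial_t\psi$, where $\Phi$ is square integrable in time and $\psi$ is a plasmon wave. Plasmons disperse like Schrödinger waves and interact quadratically with the particles. Ordinary Strichartz estimates do not control this interaction in three dimensions. We use three further ingredients.

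- **Spherically averaged Strichartz estimates**, as in work on the Zakharov and Gross–Pitaevskii equations [13, 14, 15]. We apply them to a square root of $\gamma$. This is an operator version of the random fields of [3, 6].
- **A gauge transformation**, which replaces the long-range potential $\partial_t\psi$ by the vector potential $\nabla\psi$. It loses a derivative. We recover this by partly undoing the gauge at each particle frequency.
- **A balance between resonance and damping.** A plasmon resonates with the background only at momenta where $g$ is as small as the damping rate of that plasmon. Hence even exponentially weak damping controls these resonances; see (3.6).

By time reversal we consider only $t\ge0$. Constants may depend on $g$.

## 2. Preliminaries

### 2.1 Conventions

**Rotations.** The Hilbert space $\mathfrak A=H^2(SO(3))$, with its bi-invariant norm, is an algebra and embeds in $C(SO(3))$. We treat all rotations of a solution at once. We replace a function $u(x)$ by the $\mathfrak A$-valued function $R\mapsto u(Rx)$, and a kernel by $R\mapsto K(Rx,Ry)$. These solve the same equations, and $R=I$ recovers the original solution.

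From now on, absolute values include the $\mathfrak A$-norm. The Hölder, Sobolev, Bernstein, Plancherel and Strichartz estimates remain valid. For a kernel put $|K|(x)=\|K(x,\cdot)\|_{L^2}$, so that
$$|\rho(KK'^*)|\lesssim|K|\,|K'|.$$

Rotating the space variables only translates $R$. Therefore **$|u|$, $|K|$ and $|K^*|$ are radial functions**. The same holds for tensors obtained by rotation-covariant operations. We call such fields *equivariant*. All fields in Sections 4–7 are equivariant.

**Symbols.** Write
$$K(x,y)=(2\pi)^{-6}\iint e^{i(\xi+k)\cdot x-i\xi\cdot y}\,\hat K(k,\xi)\,dk\,d\xi,\qquad \kappa=|k|.$$
Then $\widehat{\rho(K)}=(2\pi)^{-3}\int\hat K\,d\xi$. The operators $uf$ and $fu$ have symbols $\hat u(k)f(\xi)$ and $\hat u(k)f(\xi+k)$. The commutator $[p^2,\cdot]$ multiplies symbols by
$$\Omega=2k\cdot\xi+\kappa^2.$$
Put $\mathsf L=i\partial_t-[p^2,\cdot]$, and let $\mathcal IF$ be the solution of $\mathsf LK=F$, $K(0)=0$.

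**Spaces.** Fix a smooth even cutoff $\phi$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. For $\mu\in2^{\mathbb Z}$ let $\dot P_\mu=\phi(|p|/\mu)-\phi(2|p|/\mu)$. Let $P_1=\phi(|p|)$ and $P_N=\dot P_N$ for $N=2,4,\dots$.

On kernels, these projections, $\nabla$ and $H^s$ refer to the variable $x$. The $L^qL^r$ norm of a kernel is the $L^q_tL^r_x$ norm of $|K|$. Its $L^qL^r_*$ norm is that of $|K^*|$. Set
$$
\mathcal B=L^8L^{12/5},\qquad \mathcal E=L^{16/7}L^{24/7},\qquad \mathcal S=\mathcal B\cap L^4L^3 .
$$
For kernels, $\mathcal S$ also includes $L^4L^3_*$. Primes denote dual spaces. Hölder's inequality gives
$$
\mathcal E\cdot\mathcal B\subset\mathcal E',\qquad \mathcal E\cdot\mathcal E\subset\mathcal B',\qquad L^2L^3\cdot L^4L^3\subset(L^4L^3)'.\tag{2.1}
$$

For any of these spaces $Y$ put $\|K\|_{Y^\alpha}=\sup_NN^\alpha\|P_NK\|_Y$. If $\ell$ is an integer, $0<\alpha<\ell$, and the exponents satisfy Hölder's relations, then
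$$
\|uK\|_{(L^qL^r)^\alpha}\lesssim\|u\|_{L^{q_1}W^{\ell,r_1}}\|K\|_{(L^{q_2}L^{r_2})^\alpha}.\tag{2.2}
$$
Indeed, $P_N(uP_{N'}K)$ gains the factor $\min(1,N'/N)^\ell$. In the same way, multiplication by $u\in L^\infty W^{\ell,\infty}$ is bounded on every $Y^\alpha$.

### 2.2 Local theory

For $m\ge2$, the Sobolev product and trace theorems give
$$
\|[V,g+Q]\|_{\mathcal H^m}\lesssim\|\nabla V\|_{H^{m-1}}(1+\|Q\|_{\mathcal H^m}),\qquad
\|\nabla V\|_{H^{m-1/2}}\lesssim\|\nabla V\|_2+\|Q\|_{\mathcal H^m}.\tag{2.3}
$$
For $[V,g]$ we used that $g(\xi)-g(\xi+k)$ vanishes at $k=0$.

The free flow is a strongly continuous group on $\mathcal Y=\{Q=Q^*\in\mathcal H^4:\rho(Q)\in\dot H^{-1}\}$. This follows from the continuity equation
$$
\partial_t\rho(Q)=-2\nabla\cdot j,\qquad j=\operatorname{Re}\rho(pQ),\tag{2.4}
$$
which also holds for (1.1). The term $[V,g+Q]$ has zero density, so by (2.3) it is locally Lipschitz on $\mathcal Y$. Hence (1.1) is locally well posed in $\mathcal Y$. The same argument without $\mathfrak A$ gives the uniqueness in the theorem.

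Apply (2.3) and Gronwall's lemma successively with $m=2,\frac52,\dots,4$. This shows that the solution extends past any finite time up to which
$$\nabla V\in L^\infty L^2\cap L^1H^1.\tag{2.5}$$

### 2.3 Dispersive estimates

Let $\mathbb L^r=L^r(\varrho^2d\varrho;L^2(\mathbb S^2))$ in polar coordinates. On equivariant fields its norm is a constant multiple of the $L^r$ norm. We carry out duality arguments in $\mathbb L^r$ and then use this identification.

Call $(q,r)$ *allowed* if $2<q,r<\infty$ and
$$\frac s2<\frac1q<\frac{9s}4,\qquad s=\frac12-\frac1r.$$
This is an open condition. Put $\sigma=2/q+3/r-3/2$. The pairs $(8,\frac{12}5)$, $(4,3)$ and $(\frac{16}7,\frac{24}7)$ are allowed, with $\sigma=0,0,\frac14$.

Estimates of the following type, in a larger range, are due to [13, 14, 15]. We include a short proof of what we need.

**Lemma 1.** *Let $\vartheta$ range over a bounded set of smooth real functions on $\{\frac14\le|k|\le4\}$, with $|\nabla\vartheta|\ge c$ and $\nabla^2\vartheta\ge c>0$. Let $\eta$ be a smooth cutoff supported there, and $U(t)=e^{\pm it\vartheta(p)}\eta(p)$. For allowed $(q,r)$ and Hilbert-valued $h$,*
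$$\|U(t)h\|_{L^q\mathbb L^r}\lesssim\|h\|_2.$$

*Proof.* Let $G_t$ be the convolution kernel of $U(t)U(0)^*$. Unless $|x|\asymp|t|$, nonstationary phase gives $|G_t(x)|\lesssim_M(1+|t|+|x|)^{-M}$ for all $M$. By $TT^*$, this proves the estimate on any fixed ball. It remains to treat shells $R\le|x|\le2R$ with $R$ large.

We claim that, for $|t|\le R^{1/2}$ and $a,b\in[R,2R]$, the kernel $G_t(x-y)$ maps $L^2(\{|y|=b\})$ to $L^2(\{|x|=a\})$ with norm $O(\langle t\rangle^{-1/2})$. Here the spheres carry surface measure.

Cut both spheres into caps of diameter about $R^{1/2}$. Pairs of caps at distance at least $CR^{1/2}$ contribute $O(R^{-1})$ by Schur's test. Each cap has $O(1)$ remaining partners. After a rotation, two partners are graphs of bounded slope over the $(x_2,x_3)$-plane, and each lies in a slab of width $O(1)$ in $x_1$.

Between two planes $\{y_1=\text{const}\}$ and $\{x_1=\text{const}\}$, our operator is a Fourier multiplier. Its symbol is a constant times
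$$\int e^{\pm it\vartheta(k)+i(x_1-y_1)k_1}|\eta(k)|^2\,dk_1 .$$
By van der Corput's lemma, this symbol and its derivatives in $x_1,y_1$ are $O(\langle t\rangle^{-1/2})$. The embedding $W^{1,1}\subset L^\infty$ in $x_1$, and its dual in $y_1$, transfer the bound from planes to the two graphs. This proves the claim.

On the shell, $G_t$ therefore maps $\mathbb L^1$ to $\mathbb L^\infty$ with norm $O(R^{-2}\langle t\rangle^{-1/2})$. By interpolation with $L^2$, it maps $\mathbb L^{r'}$ to $\mathbb L^r$ with norm $O(R^{-4s}\langle t\rangle^{-s})$.

Young's inequality and $TT^*$ give the Strichartz constant $R^{1/(2q)-9s/4}$ on time intervals of length $R^{1/2}$. On intervals of length $R$ the constant is thus $R^{-\delta}$, where $\delta=9s/4-1/q>0$.

Finally, divide $\mathbb R$ into consecutive intervals $I_l$ of length $R$. By the decay of $G_t$, the $(l,l')$ block of $TT^*$ has norm $O(R^{-2\delta}\langle l-l'\rangle^{-2})$. So the constant is $O(R^{-\delta})$ on all of $\mathbb R$. Sum over dyadic $R$. ∎

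By scaling,
$$\|e^{\pm itp^2}\dot P_\mu h\|_{L^q\mathbb L^r}\lesssim\mu^{-\sigma}\|h\|_2.\tag{2.6}$$

We use the Christ–Kiselev lemma [16] in the following form.

**Lemma 2.** *Let $1\le q_1<q_2\le\infty$. Let $T$ be an integral operator from Banach-valued functions on a measure space $X$ to Banach-valued functions of $t$. Let $a:X\to\mathbb R$ have null level sets, and let $b=b(t)$ be real. If*
$$\|1_{b\ge c}T(1_{a<c}F)\|_{L^{q_2}}\le\|F\|_{L^{q_1}}\quad\text{for all }c\text{ and }F,$$
*then $\|T(1_{a<b(t)}F)(t)\|_{L^{q_2}}\lesssim\|F\|_{L^{q_1}}$.*

*Proof.* Take $\|F\|=1$ and put $m(c)=\|1_{a<c}F\|^{q_1}$. Up to a set where $F=0$, the condition $a<b(t)$ means $m(a)<m(b(t))$. The triangle $\{u<v\}\subset[0,1]^2$ is the disjoint union of squares $I\times J$, where $I<J$ are the two halves of a dyadic interval. The hypothesis applies to each square. Those of side $2^{-l}$ have disjoint supports in $t$, so together they contribute at most $2^{l(1/q_2-1/q_1)}$. Sum over $l$. ∎

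### 2.4 Estimates for kernels

For a symbol $b(k,\xi)$ define
$$
\widehat{M_bu}=b\,\hat u,\qquad \widehat{M^t_bK}=\int b\,\hat K\,d\xi,\qquad
[b]^2=\sup_{\tau,k}\frac1{2\kappa}\int_{\{\xi:\,\Omega=\tau\}}|b|^2\,dS(\xi).
$$
Thus $M_b$ sends functions to kernels, and $M_b^t$ sends kernels to functions.

Call $b$ *regular* if it is supported in $\kappa\le1$ and, for every $M$,
$$|b|+\kappa|\nabla_{k,\xi}b|+\kappa|\nabla^2_{k,\xi}b|\lesssim_M\langle\xi\rangle^{-M}.$$
Regular symbols remain regular after multiplication by polynomials, and satisfy $[\kappa^{1/2}b]<\infty$.

**Lemma 3.** *Let all fields be equivariant.*

(a) *Suppose $\mathsf LK=F+\nabla\cdot G$, and put*
$$d_N=\|P_NK(0)\|_2+\|P_NF\|_{\mathcal S'}+N^{3/4}\|P_NG\|_{\mathcal E'}.$$
*Then*
$$
\|P_NK\|_{L^\infty L^2\cap\mathcal S}+N^{-3/4}\|\nabla P_NK\|_{\mathcal E}\lesssim d_N,\qquad
\|M_b^tP_NK\|_{L^2L^2}\lesssim[b]\,d_N .
$$

(b) *The kernel $\mathcal IM_bu$ obeys every $L^qL^r$ or $L^qL^r_*$ estimate with $q>2$ that holds for free solutions with the same frequency support. The norm of the data is replaced by $[b]\|u\|_{L^2L^2}$.*

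(c) *If $b$ is regular and $1\le r\le\infty$, then $M_b:L^r\to L^r\cap L^r_*$ and $M_b^t:L^r+L^r_*\to L^r$ are bounded.*

(d) *If $b$ is supported in $\kappa\le1$, then*
$$\|e^{-it\Omega}M_bu\|_{L^\infty\cap L^\infty_*}\lesssim\langle t\rangle^{-3/2}\sup_k\|b(k,\cdot)\|_{W^{4,1}}\|u\|_2 .$$

*Proof.* (a), (b). Free solutions are $e^{-itp^2}K_0e^{itp^2}$, and the right factor does not change $|K|$. The usual Strichartz estimates give the bound in $\mathcal S$. Summing (2.6) over $\mu\lesssim N$ gives the bound in $\mathcal E$.

Plancherel in $t$ and Cauchy–Schwarz on the planes $\{\Omega=\tau\}$ give the smoothing estimate (compare [2])
$$\|M_b^te^{-it\Omega}K_0\|_{L^2L^2}\lesssim[b]\|K_0\|_2.$$
Compose these estimates with their duals and apply Lemma 2. In every case the time exponent of the source is smaller than that of the solution.

(c). By Plancherel in $y$, $|K|(x)$ is a constant times $\|\int e^{ik\cdot x}\hat K\,dk\|_{L^2_\xi}$. A regular symbol lies in $H^2_kL^2_\xi$, so its inverse Fourier transform in $k$ lies in $L^1_xL^2_\xi$. Young's inequality applies. For $L^r_*$, use $\xi+k$ as the variable in place of $\xi$.

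(d). For $|t|\le1$ use Cauchy–Schwarz in $k$. Otherwise write $b=\int e^{i\xi\cdot v}\check b(k,v)\,dv$, where $|\check b|\lesssim\langle v\rangle^{-4}\sup_k\|b\|_{W^{4,1}}$. By Plancherel, the function
$$\xi\mapsto\int e^{ik\cdot(x-2t\xi)-it\kappa^2}\,\check b(k,v)\,\hat u(k)\,dk$$
has $L^2$ norm $\lesssim|t|^{-3/2}\|\check b(\cdot,v)\|_\infty\|u\|_2$. Integrate in $v$. The same change of variable as in (c) treats $L^\infty_*$. ∎

The dual estimates also give scattering. If the right sides in (a) and (b) are finite on $[0,\infty)$, then $e^{it\Omega}P_NK$ and $e^{it\Omega}\mathcal IM_bu$ converge in $L^2$ as $t\to\infty$.

## 3. Plasmons

Define the linear response and the remaining density by
$$Q_1=\mathcal I[V,g],\qquad S=\rho(Q-Q_1).$$
For each $k$, Poisson's equation is a Volterra equation for $\hat V$. Its Laplace transform in time reads
$$
\kappa^2D(z,\kappa)\,\widetilde V=\widetilde S,\qquad
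D=1+\frac1{(2\pi)^3\kappa^2}\int\frac{g(\xi)-g(\xi+k)}{\Omega-iz}\,d\xi .\tag{3.1}
$$
The function $D$ is the Lindhard dielectric function, studied in [8, 9]. We need a particular decomposition of $1/D$. Put $\omega_0=\sqrt{2n}$ and
$$
h_1=\frac{z^2+4z\kappa+6\kappa^2}{(z+\kappa)^4},\qquad h_2=\frac{\kappa(4z+\kappa)}{(z+\kappa)^4},\qquad h_3=zh_1 .
$$
These satisfy $z^2h_1+\kappa^2h_2=1$.

**Lemma 4.** *For each $\kappa_0>0$ we have $|D|\gtrsim_{\kappa_0}1$ on $\{\operatorname{Re}z\ge0,\ \kappa\ge\kappa_0\}$. For small $\kappa\ge0$ there is a smooth function $\lambda(\kappa)=i\omega-\Gamma$ with*
$$
\omega=\omega_0+c\kappa^2+O(\kappa^3),\quad c>0,\qquad \Gamma\asymp\kappa^{-3}e^{-\beta\omega_0^2/(4\kappa^2)},\tag{3.2}
$$
*and there are coefficients $c_1,c_3=O(1)$, $c_2=O(\kappa)$ such that, for small $\kappa>0$,*
$$
\frac{h_j}D=\frac z{z+1}\Big(\frac{c_j}{z-\lambda}+\frac{\bar c_j}{z-\bar\lambda}\Big)+r_j .\tag{3.3}
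$$
*Each $r_j$ is bounded and holomorphic in $\operatorname{Re}z>0$. Uniformly in $\kappa$,*
$$|r_j(i\tau)|\lesssim\langle\tau\rangle^{-1},\qquad \|r_3(i\,\cdot)\|_{L^2}\lesssim\kappa^{1/8}.$$

*Proof.* **No zeros.** The marginal $\varphi(u)=(2\pi)^{-3}\int g(u,\xi')\,d\xi'$ satisfies $\varphi'(u)=-(2\pi)^{-2}u\,g(u,0,0)$. Hence
$$a_\kappa(u)=\kappa^{-1}\big(\varphi(u-\kappa/2)-\varphi(u+\kappa/2)\big)$$
is a smooth family of odd Schwartz functions for $\kappa\geq0$. They are positive for $u>0$, and $\int ua_\kappa=n$. We have
$$
D=1+\int\frac{2u\,a_\kappa(u)}{z^2+4\kappa^2u^2}\,du=1+\frac1{2\kappa^2}\,C_\kappa\Big(\frac{-iz}{2\kappa}\Big),
$$
where
$$C_\kappa(v)=\int\frac{a_\kappa(u)}{u+v}\,du=i\int_0^\infty e^{-ivs}\hat a_\kappa(s)\,ds$$
extends continuously to $\operatorname{Im}v\le0$.

The first formula for $D$ excludes zeros in $\operatorname{Re}z>0$: either $\operatorname{Im}D\ne0$, or $z^2>0$ and $D>1$. For real $v$ we have $\operatorname{Im}C_\kappa(v)=-\pi a_\kappa(v)$ and $C_\kappa(0)>0$. So neither $D$ nor $C_\kappa$ vanishes on the boundary.

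Since $|\hat a_\kappa(s)|\le|s\hat\varphi(s)|$, we also have $D\to1$ as $\kappa+|z|\to\infty$ with $\kappa\ge\kappa_0$. This proves the first assertion.

**The pole.** Put $e(\tau)=D(i\tau,\kappa)$. Repeated integration by parts in $s$ gives an expansion of $C_\kappa$ in powers of $1/v$, which may be differentiated. Thus $e$ is smooth in $(\tau,\kappa)$ for $\tau\ne0$, $\kappa\ge0$, and
$$
e=1-\frac{\omega_0^2}{\tau^2}-\frac{8\kappa^2}{\tau^4}\int u^3a_\kappa\,du+O(\kappa^4\tau^{-6})\qquad(|\tau|\ge\kappa).\tag{3.4}
$$
On $J=[\omega_0/2,3\omega_0/2]$ we have $\operatorname{Re}e'\gtrsim1$ for small $\kappa$. So $\operatorname{Re}e$ has a unique zero $\tau_*=\omega_0+c\kappa^2+O(\kappa^3)$ in $J$, with $c>0$. Set
$$\lambda=i\tau_*-i\,e(\tau_*)/e'(\tau_*).$$
Here $e(\tau_*)=-i\pi a_\kappa(\tau_*/2\kappa)/(2\kappa^2)$. Also $\tau_*/2\kappa=\omega_0/2\kappa+O(\kappa)$. So (H) and the formula for $\varphi'$ give (3.2).

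**The remainders.** Let $\ell(\tau)=-ie'(\tau_*)(i\tau-\lambda)$ be the affine Taylor polynomial of $e$ at $\tau_*$. On $J$ we have $|e|,|\ell|\gtrsim|\tau-\tau_*|$ and $e-\ell=O(|\tau-\tau_*|^2)$. Hence $1/e-1/\ell$ is bounded there. Choose
$$c_j=\frac i{e'(\tau_*)}\,\frac{(z+1)h_j(z)}z\Big|_{z=i\tau_*}.$$
Then $r_j(i\tau)$ is uniformly bounded on $J$, and by conjugation on $-J$.

Outside $\pm J$ we have $|e|\gtrsim1+(\tau^2+\kappa^2)^{-1}$. For $|\tau|\ge C\kappa$ this follows from (3.4). For $|\tau|\le C\kappa$ it follows from the nonvanishing of $C_\kappa$ and compactness. Since $|h_1|+|h_2|\lesssim(\tau^2+\kappa^2)^{-1}$, we obtain $|r_j|\lesssim\langle\tau\rangle^{-1}$. For fixed $\kappa>0$, every term in (3.3) is bounded and holomorphic in the right half-plane.

At $\kappa=0$ we have $c_3=(1+i\omega_0)/(2i\omega_0)$. Then $h_3/D$ and the pole term in (3.3) both equal $z/(z^2+\omega_0^2)$.

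Now let $\tau$ be at distance at least $\kappa^{1/4}$ from $\{0,\pm\omega_0\}$, and compare with $\kappa=0$. Use (3.4) together with
$$zh_3=1+O(\kappa^3/|\tau|^3),\qquad c_3=c_3(0)+O(\kappa),\qquad \lambda=i\omega_0+O(\kappa^2).$$
This gives $|r_3|\lesssim\kappa^{1/2}\langle\tau\rangle^{-1}$. The remaining set of $\tau$ has measure $O(\kappa^{1/4})$, and the $L^2$ bound follows. ∎

Fix $\kappa_0$ small, and put $\chi=\phi(\kappa/\kappa_0)$ and $\chi_1=\phi(\kappa/2\kappa_0)$. Functions of $k$ act on functions of $x$ as Fourier multipliers. For $\mu\le4\kappa_0$ define
$$
\|u\|_\mu=\|u\|_{L^\infty L^2\cap\mathcal S}+\mu^{1/4}\|u\|_{\mathcal E}+\|\Gamma^{1/2}u\|_{L^2L^2}.
$$

**Lemma 5.** *Suppose $(\partial_t-\lambda)w=F_1+F_2+F_3$, with all fields equivariant. Then*
$$
\|\dot P_\mu w\|_\mu\lesssim\|\dot P_\mu w(0)\|_2+\|F_1\|_{\mathcal S'}+\mu^{-1/4}\|F_2\|_{\mathcal E'}+\|\Gamma^{-1/2}\dot P_\mu F_3\|_{L^2L^2}.
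$$
*The estimate remains valid if bounded covariant Fourier multipliers are applied to the $F_j$ in the equation.*

*Proof.* By (3.2), Lemma 1 applies to $\mu^{-2}(\omega(\mu|k|)-\omega_0)$. So (2.6) holds for $e^{\pm it\omega}$. Next write
$$e^{-t\Gamma}=\int_0^\infty e^{-s}\,1_{\{\Gamma<s/t\}}\,ds.$$
Apply Lemma 2 on frequency space, with $q_1=2$, $a=\Gamma$ and $b=s/t$. It gives (2.6) for $e^{t\lambda}$ and $e^{t\bar\lambda}$ on $t\ge0$. If necessary, first replace $\Gamma$ by $\Gamma+\delta\kappa$, whose level sets are null for all but countably many $\delta$, and let $\delta\downarrow0$.

Also $\|\Gamma^{1/2}e^{t\lambda}h\|_{L^2L^2}\le\|h\|_2$. This proves the homogeneous estimate and its dual.

For $s<c\le t$ we have $e^{(t-s)\lambda}=e^{(t-c)\lambda}e^{(c-s)\lambda}$. So the corresponding block of the Duhamel operator factors through $L^2$, where a bounded multiplier may be inserted. Lemma 2 gives all cases except $L^2L^2\to L^2L^2$. That case is Young's inequality in $t$ for each $k$. ∎

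A plasmon resonates with the particles where $\Omega=-\omega$. We isolate this set with the cutoff
$$\zeta(k,\xi)=\phi\big((\Omega+\omega)/\kappa^2\big).$$

**Lemma 6.** *If $h(k,\xi)$ is a polynomial times $f(\xi)$, then*
$$m_h=\frac{\chi_1(1-\zeta)\,h}{\Omega-i\lambda}\quad\text{is regular.}\tag{3.5}$$
*On the support of $\zeta$ we have $|\xi|,|\xi+k|\gtrsim1/\kappa$. For $l\ge0$ and $\mu\le4\kappa_0$,*
$$\big[\,1_{\mu/2\le\kappa\le2\mu}\,\Gamma^{-1/2}\langle\xi\rangle^l\zeta f\,\big]\lesssim_l\mu^{1-l}.\tag{3.6}$$

*Proof.* For $|\xi|\le c/\kappa$ we have $\zeta=0$ and $|\Omega-i\lambda|\gtrsim1$. Also $\nabla_k\lambda=O(1)$ and $\nabla_k^2\lambda=O(1/\kappa)$. For $|\xi|\ge c/\kappa$, the denominator has modulus at least $\kappa^2$ on the support of $1-\zeta$. All losses are then powers of $\langle\xi\rangle$, which $f$ absorbs. This proves (3.5).

On the support of $\zeta$, the component of $\xi$ along $k$ is $-\omega_0/2\kappa+O(\kappa)$. Its square is $\omega_0^2/4\kappa^2+O(1)$. Hence (H) and (3.2) give
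$$
\frac1\kappa\int_{\{\Omega=\tau\}}\langle\xi\rangle^{2l}\zeta^2g\,dS\lesssim\kappa^{-1-2l}e^{-\beta\omega_0^2/(4\kappa^2)}\asymp\kappa^{2-2l}\,\Gamma .\qquad∎
$$

Lemmas 5 and 6 also hold with $(\lambda,\omega)$ replaced by $(\bar\lambda,-\omega)$. This covers the complex conjugate terms below.

## 4. Decomposition of the potential

Let $Q$ be the local solution on $[0,T]$. Space-time norms now refer to this interval.

We have the identities
$$\Omega^2=4\,(k\cdot(\xi+k))(k\cdot\xi)+\kappa^4,\qquad \rho([p^2,[V,Q]])=-2\nabla\cdot(\rho(Q)\nabla V).$$
Differentiate $S$ twice, using $\mathsf L(Q-Q_1)=[V,Q]$ and $\rho(Q)=-\Delta V$. With summation over repeated indices, this gives
$$
\partial_t^2S=-\Delta\Theta,\qquad \Theta=(-\Delta)^{-1}\partial_j\partial_l\Xi_{jl}+\Delta S,\tag{4.1}
$$
$$
\Xi_{jl}=4\rho\big(p_j(Q-Q_1)p_l\big)-2\,\partial_jV\partial_lV+\delta_{jl}|\nabla V|^2 .
$$
By the local theory, $S\in C_tH^{5/2}$ and $\Theta\in C_tL^2$.

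The initial density and current have $L^1$ norm $O(\varepsilon^2)$. Thus $s_0=\hat S(0)$ and $s_1=\partial_t\hat S(0)$ satisfy
$$|s_0|\lesssim\varepsilon^2,\qquad|s_1|\lesssim\varepsilon^2\kappa.$$
By (4.1), $z^2\widetilde S=\kappa^2\widetilde\Theta+zs_0+s_1$. So (3.1) becomes
$$
\widetilde V=\frac{h_1}D\big(\widetilde\Theta+\kappa^{-2}s_1\big)+\frac{h_2}D\,\widetilde S+\frac{h_3}D\,\kappa^{-2}s_0 .\tag{4.2}
$$

Guided by (3.3), define $w$, $\psi$, $A$ and $\Phi$ by
$$
(\partial_t-\lambda)w=\Sigma:=\chi(c_1\Theta+c_2S),\qquad \hat w(0)=\chi\kappa^{-2}(c_1s_1+c_3s_0),\tag{4.3}
$$
$$
(\partial_t+1)\psi=w+\bar w,\quad\psi(0)=0,\qquad A=\nabla\psi,\qquad \Phi=V-\partial_t\psi .
$$
The functions $\psi$ and $\Phi$ are real, and
$$
\widetilde\Phi=\frac{1-\chi}{\kappa^2D}\,\widetilde S+\chi\big(r_1\widetilde\Theta+r_2\widetilde S+\kappa^{-2}r_1s_1+\kappa^{-2}r_3s_0\big).
$$
To justify the Laplace transforms, extend $\hat S(\cdot,k)$ past $T$ as a compactly supported $H^2$ function. All the multipliers are bounded and holomorphic in $\operatorname{Re}z>0$, hence causal. So the formulas on $[0,T]$ involve only the restrictions of $S$ and $\Theta$ to $[0,T]$.

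Put $\mathcal R=L^2(\dot H^{1/2}\cap\dot H^{5/2})\subset L^2W^{2,3}$. Plancherel's theorem and Lemma 4 give
$$
\|\Phi\|_{\mathcal R}+\|\Sigma\|_{L^2\dot H^{1/2}}\lesssim\varepsilon^2+\|S\|_{L^2\dot H^{1/2}}+\|P_1\Theta\|_{L^2\dot H^{1/2}} .\tag{4.4}
$$
For the term with $s_0$ we used $\int_{\kappa\le1}\kappa^{1-4+1/4}\,dk<\infty$.

Our bootstrap quantity is
$$
\mathsf M=\mathsf M(T)=\|\Phi\|_{\mathcal R}+\|\Sigma\|_{L^2\dot H^{1/2}}+\sup_\mu\mu^{1/2}\|\dot P_\mu w\|_\mu .
$$
It is finite and continuous in $T$, because $\Sigma\in C_tL^2$ and hence $w\in C_t\dot B^{1/2}_{2,\infty}$. Also $\mathsf M(0)\lesssim\varepsilon^2$.

**Proposition 7.** *If $\mathsf M$ and $\varepsilon$ are small enough, independently of $T$, then $\mathsf M\lesssim\varepsilon^2+\mathsf M^2$.*

We prove this in the next two sections. The definition of $\mathsf M$ gives
$$
\|\dot P_\mu(\psi,\partial_t\psi)\|_{\mathcal B}\lesssim\mu^{-1/2}\mathsf M,\qquad
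\|(A,\partial_tA,\nabla w)\|_{L^\infty L^2\cap\mathcal S\cap\mathcal E}+\|\psi\|_{L^\infty L^\infty}\lesssim\mathsf M.\tag{4.5}
$$
The dyadic sums in the second bound converge absolutely. Since the frequencies are bounded, that bound also holds for all spatial derivatives and for larger spatial exponents.

## 5. Estimates for a square root of the state

Let $U_V$ and $U_\Phi$ be the propagators of $p^2+V$ and $p^2+\Phi$. Define
$$
f+Z=e^{i\psi}U_V\,f\,U_\Phi^*,\qquad K_j(t)=e^{i\psi}U_V\,K_j\,U_\Phi^* .
$$
Then
$$
e^{i\psi}\gamma e^{-i\psi}=g+Q^\psi,\qquad Q^\psi=Zf+fZ^*+ZZ^*+K_1K_2^*.\tag{5.1}
$$
Put $\{p,A\}=p\cdot A+A\cdot p$ and $W=A^2-\{p,A\}$. Since $e^{i\psi}pe^{-i\psi}=p-A$,
$$
\mathsf LZ=[\Phi,f+Z]+W(f+Z),\qquad \mathsf LK_j=[\Phi,K_j]+WK_j .
$$
The factor $U_\Phi^*$ makes $\Phi$ enter through a commutator, which is needed at low frequency.

We split
$$Z=Z_1+Z_2,\qquad Z_1=\mathcal I\big([\Phi,f]-\{p,A\}f\big).$$
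All these kernels lie in $C([0,T];\mathcal H^4)$. To see this, note that the sources $[\Phi,f]$, $\{p,A\}f$ and $A^2f$ lie in this space. After multiplication by $e^{-i\psi}$, the equations for $Z$ and $K_j$ have only the potentials $V$ and $\Phi$ as coefficients, and these act boundedly on $\mathcal H^4$.

Define
$$\|K\|_{X^\alpha}=\|K\|_{\mathcal S^\alpha}+\|\nabla K\|_{\mathcal E^{\alpha-3/4}},\qquad X=X^{3/2}.$$
By Sobolev embedding, the $X$ norms of our kernels are finite.

**Lemma 8.** $\|Z_1\|_{X^3}+\|Z_1\|_{L^\infty H^{1/3}}\lesssim\mathsf M$.

*Proof.* For $\mathcal I[\Phi,f]$, apply Lemma 3(b) with
$$b=\langle\xi+k\rangle^3\,\frac{f(\xi)-f(\xi+k)}{\kappa^{1/2}\langle k\rangle^2}.$$
We have $|b|\lesssim\kappa^{1/2}(\langle\xi\rangle^{-2}+\langle\xi+k\rangle^{-2})$, so $[b]\lesssim1$.

Next, $\{p,A\}f=iM_{\Omega f}\psi$, and $\psi$ is the time convolution of $w+\bar w$ with $e^{-t}1_{t>0}$. So it suffices to estimate $\mathcal IM_{\Omega f}w$.

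Let $m$ be the regular vector symbol (3.5) with $h=(2\xi+k)f$, and put $B=-M_{m\cdot k}w$. Then $\mathsf LB=M_{(1-\zeta)\Omega f}w-iM_{m\cdot k}\Sigma$. This gives the normal form identity
$$
\mathcal IM_{\Omega f}w=B-e^{-it\Omega}B(0)+i\,\mathcal IM_{m\cdot k}\Sigma+\sum_\mu Y_\mu,\qquad Y_\mu=\mathcal IM_{\zeta\Omega f}\dot P_\mu w.\tag{5.2}
$$
The first two terms are controlled by the norms of $\nabla w$ in (4.5), by Lemma 3(a),(c). The third is controlled by $\|\Sigma\|_{L^2\dot H^{1/2}}$, by Lemma 3(b).

On the support of $\zeta$ we have $|\Omega|\lesssim1$. By (3.6) and Lemma 3(b), $\langle p\rangle^lY_\mu$ obeys the estimates of a free solution with data of size $\mu^{1/2-l}\mathsf M$. For $l=1/3$ this is summable, which gives the $L^\infty H^{1/3}$ bound.

For the $X^3$ bound take $l=4$. Let $(q,r)$ be one of our three pairs, and choose $\theta<1$ such that $(\theta q,\theta r)$ is still allowed. This pair has $\sigma>0$, and both frequencies of $Y_\mu$ are $\gtrsim1$. So (2.6) gives
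$$\|\langle p\rangle^4Y_\mu\|_{L^{\theta q}(L^{\theta r}\cap L^{\theta r}_*)}\lesssim\mu^{-7/2}\mathsf M.$$

On the other hand, for $\kappa\asymp\mu$ the symbol $\langle\xi+k\rangle^4\zeta\Omega f$ is $O(\mu^M)$ in $W^{4,1}_\xi$ for every $M$, because $|\xi|\gtrsim1/\mu$ on its support. Integrating Lemma 3(d) in time gives
$$\|\langle p\rangle^4Y_\mu\|_{L^\infty(L^\infty\cap L^\infty_*)}\lesssim_M\mu^M\mathsf M.$$
Hölder's inequality between the last two bounds gives $\|\langle p\rangle^4Y_\mu\|_{\mathcal S\cap\mathcal E}\lesssim\mu\mathsf M$. Sum over $\mu$. ∎

The next lemma removes the derivative loss caused by $W$.

**Lemma 9.** *Let $K\in C([0,T];\mathcal H^4)$ solve $\mathsf LK=[\Phi,K]+WK+F+\nabla\cdot G$. If $\mathsf M$ is small, then*
$$\|K\|_X\lesssim\mathsf D:=\|K(0)\|_{H^{3/2}}+\|F\|_{(\mathcal S')^{3/2}}+\|G\|_{(\mathcal E')^{9/4}} .$$

*Proof.* Fix $N$ and set
$$\psi^N=\sum_{\mu>1/N}\dot P_\mu\psi,\qquad a=\nabla(\psi-\psi^N),\qquad K^N=e^{-i\psi^N}K .$$
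By (4.5),
$$\|\partial_t\psi^N\|_{\mathcal B}+N\|a\|_{\mathcal B}\lesssim N^{1/2}\mathsf M.\tag{5.3}$$
We also have, uniformly in $N$,
$$\|K^N-K\|_X\lesssim\mathsf M\|K\|_X.\tag{5.4}$$
Indeed, $e^{-i\psi^N}-1$ is $O(\mathsf M)$ in $L^\infty W^{3,\infty}$, so (2.2) applies. For the additional term $(\nabla e^{-i\psi^N})K$ in the $\mathcal E$ norm, put the first factor in $L^{16/3}W^{2,\infty}$. The second lies in $(L^4L^{24/7})^{11/8}$ by Bernstein's inequality.

The kernel $K^N$ has initial value $K(0)$ and solves
$$
\mathsf LK^N=[\Phi,K^N]+a^2K^N+\big(\partial_t\psi^N-\{p,a\}\big)K^N+e^{-i\psi^N}(F+\nabla\cdot G).
$$
We apply Lemma 3(a) to this equation at the single frequency $N$, and claim that
$$N^{3/2}d_N\lesssim\mathsf D+\mathsf M\|K\|_X.\tag{5.5}$$

The first two terms are bounded in $(\mathcal S')^{3/2}$ by (2.1) and (2.2), because $\|\Phi\|_{L^2W^{2,3}}+\|a^2\|_{L^2W^{2,3}}\lesssim\mathsf M$. For $K^N\Phi$ we use the $L^4L^3_*$ norm; right multiplication commutes with $P_N$.

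If $N\le4$, then $\psi^N=0$. We write
$$-\{p,A\}K=i\nabla\cdot(AK)+iA\cdot\nabla K.\tag{5.6}$$
By (2.1), $AK\in\mathcal E'$ and $A\cdot\nabla K\in\mathcal B'$, with norms $O(\mathsf M\|K\|_X)$. This gives (5.5).

If $N\ge8$, a source in $\mathcal E'$ at frequency $N$ can be written as a divergence. It then contributes $N^{-1/4}$ times its norm to $d_N$. Together with (2.2), this handles $F$ and $\nabla\cdot G$.

In the remaining term, only frequencies of $K^N$ between $N/4$ and $4N$ occur. That part of $K^N$ has $\mathcal E$ norm $O(N^{-7/4}\|K\|_X)$. By (5.3) and (2.1), the contribution of this term to $N^{3/2}d_N$ is at most a constant times
$$N^{3/2}\cdot N^{-1/4}\cdot N^{1/2}\mathsf M\cdot N^{-7/4}\|K\|_X=\mathsf M\|K\|_X .$$
This proves (5.5).

Lemma 3(a) and (5.4) now bound the frequency-$N$ part of $\|K\|_X$ by $C(\mathsf D+\mathsf M\|K\|_X)$. Take the supremum over $N$ and absorb the last term. ∎

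Apply Lemma 9 to $K_j$ with $F=G=0$, and to $Z_2$ with
$$F=[\Phi,Z_1]+A^2(f+Z_1)+iA\cdot\nabla Z_1,\qquad G=iAZ_1 .$$
For $Z_2$, Lemma 8 together with (2.1), (2.2) and (4.5) gives $\mathsf D\lesssim\mathsf M^2$. Hence
$$\|Z\|_X\lesssim\mathsf M,\qquad\|K_j\|_X\lesssim\varepsilon.\tag{5.7}$$

Now return to the equation for $Z_2$ and use (5.6):
$$
\mathsf LZ_2=F_2+\nabla\cdot G_2,\qquad F_2=[\Phi,Z]+A^2(f+Z)+iA\cdot\nabla Z,\quad G_2=iAZ .
$$
The same product estimates and (5.7) give
$$
\|F_2\|_{(\mathcal S')^{3/4}}+\|G_2\|_{(\mathcal E')^{3/2}}\lesssim\mathsf M^2,\qquad\text{so}\qquad d_N(Z_2)\lesssim N^{-3/4}\mathsf M^2 .\tag{5.8}
$$
Likewise $d_N(K_j)\lesssim N^{-3/4}\varepsilon$. With Lemma 8, this yields
$$\|Z\|_{L^\infty H^{1/3}}\lesssim\mathsf M,\qquad\|K_j\|_{L^\infty H^{1/3}}\lesssim\varepsilon.\tag{5.9}$$

## 6. Closing the bootstrap

Put $\mathbf Z=(Z,K_1,K_2)$, $\nu=\mathsf M+\varepsilon$, and
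$$\mathsf U=|A|+|\partial_tA|+|\nabla\mathbf Z|+|A||\mathbf Z| .$$
By (4.5) and (5.7), treating $|A||\mathbf Z|$ as in the proof of (5.4),
$$\|\mathsf U\|_{\mathcal E\cap\mathcal S}+\|\mathbf Z\|_{\mathcal S}\lesssim\nu .\tag{6.1}$$

**Lemma 10.** *We have $\|\nabla V\|_{L^\infty H^{1/6}}\lesssim\mathsf M+\varepsilon^2$. Each $P_N\nabla V$ is uniformly continuous in time with values in $L^2$, uniformly in $T$.*

*Proof.* By (5.1), $|\rho(Q)|\lesssim|Z|+|\mathbf Z|^2$. We have $H^{1/3}\subset L^{18/7}$ and $L^{9/7}\subset H^{-5/6}$. So (5.9) bounds $\rho(Q)$ in $L^\infty H^{-5/6}$ by $C(\mathsf M+\varepsilon^2)$. This controls $(1-P_1)\nabla V$.

By (2.4), $\partial_t\nabla V$ is a bounded multiplier applied to $j$. By (5.1),
$$j=\operatorname{Re}\rho\big(p(Zf+fZ^*)\big)-nA+O(\mathsf U|\mathbf Z|).$$
After applying $P_N$, the first two terms are $O_N(\mathsf M)$ in $L^\infty L^2$, by Cauchy–Schwarz in $\xi$. The last term is $O(\nu^2)$ in $L^4L^{6/5}$. Hence, for $|t-t'|\le1$,
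$$\|P_N\nabla V(t)-P_N\nabla V(t')\|_2\lesssim_N|t-t'|^{3/4}(\mathsf M+\varepsilon^2).$$

Finally, $\nabla V=\nabla\Phi+\partial_tA$ is $O(\mathsf M)$ in $L^2L^2+L^\infty L^2$. To bound $P_1\nabla V(t)$, average over $t'\in[t-1,t]$ if $t\ge1$, and take $t'=0$ otherwise. ∎

In particular $\nabla\Phi$ is $O(\nu)$ in $L^2L^2\cap L^\infty L^2$.

*Proof of Proposition 7.*

**Step 1: structure of the sources.** We have
$$Z_1f+fZ_1^*=Q_1+i[\psi,g].$$
Indeed, both sides vanish at $t=0$, and $\mathsf L$ maps both to $[\Phi-\{p,A\},g]$.

The term $[\psi,g]$ has zero density. Also $\partial_j\partial_l\,\rho(p_j[\psi,g]p_l)=0$, because the corresponding integrand is odd under $\xi\mapsto-\xi-k$. So this term may be dropped from $\Xi$ in (4.1). Moreover,
$$\rho(p_j\gamma p_l)=\rho\big((p_j-A_j)(g+Q^\psi)(p_l-A_l)\big),\qquad\rho(pg)=0.$$
Expanding by (5.1), we may therefore write $S=S^{\rm lin}+S^{\rm q}$ and $\Xi=\Xi^{\rm lin}+\Xi^{\rm q}$, where
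$$
S^{\rm lin}=\rho(Z_2f+fZ_2^*),\qquad \Xi^{\rm lin}_{jl}=4\rho\big(p_j(Z_2f+fZ_2^*)p_l\big),
$$
$$
|\nabla S^{\rm q}|\lesssim\mathsf U|\mathbf Z|,\qquad|\Xi^{\rm q}|\lesssim\mathsf U(\mathsf U+|\mathbf Z|)+|\nabla\Phi|^2 .
$$

The function $|\nabla\Phi|^2$ is $O(\nu^2)$ in every $L^qL^1$, $1\le q\le\infty$. By (6.1), (2.1) and Bernstein's inequality,
$$
\|\nabla S^{\rm q}\|_{\mathcal E'\cap L^2L^{3/2}}+\|P_1\Xi^{\rm q}\|_{\mathcal E'\cap L^2L^2}\lesssim\nu^2 .\tag{6.2}
$$

The terms $S^{\rm lin}$ and $P_1\Xi^{\rm lin}$ are sums of bounded multipliers applied to $M_h^tZ_2$ and its complex conjugate. Here $h=\xi^{\otimes l}f(\xi)$ with $l\le2$.

**Step 2: the regular part.** Since $[\kappa^{1/2}h]\lesssim1$, Lemma 3(a) and (5.8) give
$$\|M_h^tZ_2\|_{L^2\dot H^{1/2}}\lesssim\mathsf M^2.$$
Combine this with (6.2), the embedding $\dot W^{1,3/2}\subset\dot H^{1/2}$, and (4.4). We obtain
$$\|\Phi\|_{\mathcal R}+\|\Sigma\|_{L^2\dot H^{1/2}}\lesssim\nu^2 .$$

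**Step 3: the plasmon.** We apply Lemma 5 to (4.3). The initial data contribute $O(\mu^{-1/2}\varepsilon^2)$ to $\|\dot P_\mu w\|_\mu$.

Since $c_2=O(\kappa)$, the source $\Sigma$ is a sum of bounded multipliers, supported in $\operatorname{supp}\chi$, applied to $P_1\Xi$ and $\nabla S$. By (6.2), the quadratic parts contribute $O(\mu^{-1/4}\nu^2)$.

It remains to treat $M_h^tZ_2$. Let $m=m_h$ be the regular symbol (3.5). On $\operatorname{supp}\chi$,
$$
M_h^tZ_2=i(\partial_t-\lambda)M_m^tZ_2-M_m^t(F_2+\nabla\cdot G_2)+M_{\zeta h}^tZ_2 .
$$

The first term contributes a bounded multiplier of $M_m^tZ_2$ to $w$, since $Z_2(0)=0$. By Lemma 3 and (5.8), this function is $O(\mathsf M^2)$ in $L^\infty L^2\cap L^2\dot H^{1/2}$. By interpolation and Bernstein's inequality, its frequency-$\mu$ part has $L^qL^r$ norm
$$O\big(\mu^{3/2-3/r-1/q}\,\mathsf M^2\big).$$
The exponent is positive for our three pairs, and $\Gamma\lesssim\kappa$. So its $\|\cdot\|_\mu$ norm is $O(\mathsf M^2)$.

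The second term is $O(\mathsf M^2)$ in $\mathcal S'+\mathcal E'$, by Lemma 3(c) and (5.8). It contributes $O(\mu^{-1/4}\mathsf M^2)$.

The third term involves only $P_NZ_2$ with $N\gtrsim1/\mu$. By (3.6) with $l=2$, Lemma 3(a) and (5.8),
$$
\|\Gamma^{-1/2}\dot P_\mu M_{\zeta h}^tZ_2\|_{L^2L^2}\lesssim\mu^{-1}\sum_{N\gtrsim1/\mu}N^{-3/4}\mathsf M^2\lesssim\mu^{-1/4}\mathsf M^2 .
$$

Altogether $\mu^{1/2}\|\dot P_\mu w\|_\mu\lesssim\nu^2$. Hence $\mathsf M\lesssim\varepsilon^2+\mathsf M^2$. ∎

## 7. Proof of the theorem

**Global existence and stability.** Proposition 7 and continuity give $\mathsf M(T)\lesssim\varepsilon^2$ on the whole interval of existence. By Lemma 10 and $\nabla V=\nabla\Phi+\partial_tA$, the criterion (2.5) holds on finite intervals. So the solution is global, and all our bounds hold on $[0,\infty)$.

The $L^4L^3$ bound on $\nabla V$ follows from (4.5) and
$$\nabla\Phi\in L^2H^{3/2}\cap L^\infty L^2\subset L^4L^3.$$
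For $Q$ we use
$$
Q=e^{-i\psi}Q^\psi e^{i\psi}+e^{-i\psi}[g,e^{i\psi}],\qquad\|[g,e^{i\psi}]\|_{\rm HS}+\|\psi\|_\infty\lesssim\|A\|_2 .\tag{7.1}
$$
Together with (5.1) and (5.9), this proves assertion 1.

**Damping.** For each $\mu$, the rate $\Gamma$ is bounded below on the support of $\dot P_\mu$. So $\dot P_\mu w$ and its time derivative lie in $L^2L^2$, and therefore $\|\dot P_\mu w(t)\|_2\to0$. Since $\|\nabla\dot P_\mu w\|_{L^\infty L^2}\lesssim\mu^{1/2}$, we get $\|\nabla w(t)\|_2\to0$. Hence
$$\|A(t)\|_2+\|\partial_tA(t)\|_2\to0 .\tag{7.2}$$

Since $\nabla\Phi\in L^2L^2$, the average of $\|\nabla V\|_2$ over $[t,t+\delta]$ tends to zero for each $\delta>0$. The uniform continuity in Lemma 10 then gives $\|P_N\nabla V(t)\|_2\to0$ for each $N$. The $H^{1/6}$ bound controls the high frequencies uniformly. This proves assertion 2.

**Scattering.** The sequences $d_N(Z_2)$ and $d_N(K_j)$ are summable. By the remark after Lemma 3, $e^{it\Omega}Z_2$ and $e^{it\Omega}K_j$ converge in Hilbert–Schmidt norm. So does $e^{it\Omega}\mathcal I[\Phi,f]$.

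The same holds for each $e^{it\Omega}\mathcal IM_{\Omega f}\dot P_\mu\psi$, because $\dot P_\mu\psi\in L^2L^2$. By (5.2) and the estimates following it, the sum of these terms over $\mu\le\delta$ is bounded in $L^\infty L^2$ by
$$C\big(\delta^{1/2}+\|1_{\kappa\le2\delta}\,\Sigma\|_{L^2\dot H^{1/2}}\big).$$
This tends to zero with $\delta$. Hence $e^{it\Omega}Z$ converges.

Conjugation by $e^{itp^2}$ preserves products and adjoints, and fixes $f$. So (5.1) shows that $e^{itp^2}Q^\psi e^{-itp^2}$ converges in Hilbert–Schmidt norm. By (7.1) and (7.2), $\|Q-Q^\psi\|_{\rm HS}\to0$. This proves assertion 3. ∎
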